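\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{conj}[subsection]{Conjecture}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\conv}{conv}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fw}{\mathfrak w}

\title{Singularities on Frobenius split fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Shokurov's conjecture on the discriminant of Fano type fibrations,
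in every dimension and every positive characteristic, for pairs which are
Frobenius split over the base. In particular, on a Frobenius split
$\epsilon$-lc Fano fibration, fibre multiplicities in codimension one admit a
bound in terms of $\epsilon$ and the dimension. The bounds are independent of
the characteristic, so they also give the conjecture in characteristic zero.
The proof in characteristic $p$ does not use resolution of singularities,
vanishing theorems or the minimal model program.
\end{abstract}

\maketitle

\section{Introduction}

The ground field $k$ is algebraically closed, of characteristic $p>0$ unless we
say otherwise. None of our constants depends on $k$ or $p$.

Let $f\colon X\to Z$ be a contraction of normal varieties and $(X,B)$ a pair.
A prime divisor $E$ over $X$ \emph{lies above} a prime divisor $D$ over $Z$ if
$\ord_E$ restricts on $k(Z)$ to $m(E/D)\ord_D$ with $m(E/D)>0$. Put
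$$
t_D(X,B)=\inf_{E\text{ above }D}\ \frac{a(E,X,B)}{m(E/D)},
$$
where $a(E,X,B)$ is the log discrepancy. This is the lc threshold of the fibre
over the generic point of $D$. The numbers $1-t_D(X,B)$ are the coefficients of
the discriminant b-divisor. Shokurov's conjecture, which extends one of
M\textsuperscript{c}Kernan, predicts that they stay away from $1$.

\begin{conj}\label{conj}
For all $d\in\N$ and $\epsilon>0$ there is $\delta>0$ such that
$t_D(X,B)\ge\delta$ for every prime divisor $D$ over $Z$, provided that
\begin{itemize}
\item $(X,B)$ is a $d$-dimensional $\epsilon$-lc pair,
\item $K_X+B\sim_\Q0/Z$, and
\item $-K_X$ is big over $Z$.
\end{itemize}
\end{conj}

In characteristic zero, special cases were treated in \cite{MP,AB,Bi16}.
Birkar and Y.~Chen \cite{BC} proved the conjecture for toric fibrations after
averaging $B$ with the toric boundary, and deduced a bound for fibre
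multiplicities. Birkar \cite{Bi23} then proved it in general. Related
conjectures on klt complements and Cartier sections are treated in
\cite{OA1,OA2}.

Birkar's proof rests on the minimal model program, on boundedness of
complements \cite{Bi19}, and on boundedness of Fano varieties \cite{Bi21}.
These tools are missing in higher dimension in characteristic $p$. Boundedness
of Fano varieties is available there for threefolds in large characteristic, by
work of J.~Liu and X.~Jiang (see \cite{Ji}), and in all dimensions under a lower
bound on the global $F$-signature \cite{Fs}. Fano fibrations can also behave
badly in small characteristic \cite{Ta}. I know of no earlier result on
Conjecture \ref{conj} in positive characteristic and arbitrary dimension outside
the toric case.

The toric boundary used in \cite{BC} is the divisor of a Frobenius splitting.
We show that this property alone suffices. Pairs which are \emph{$F$-split over
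$Z$} are defined in \ref{S:cartier}. They include toric pairs and globally
$F$-regular pairs.

\begin{thm}\label{T:main}
For all $d\in\N$ and $\epsilon>0$ there is $\delta>0$ with the following
property. Let $f\colon X\to Z$ be a contraction such that
\begin{itemize}
\item $(X,B)$ is a $d$-dimensional $\epsilon$-lc pair,
\item $-(K_X+B)$ is semi-ample over $Z$, for example $K_X+B\sim_\Q0/Z$,
\item $-K_X$ is big over $Z$, and
\item $(X,B)$ is $F$-split over $Z$.
\end{itemize}
Then $t_D(X,B)\ge\delta$ for every prime divisor $D$ over $Z$.
\end{thm}

No condition is imposed on the coefficients of $B$, on Cartier indices, or on
the power of Frobenius which splits.

\begin{cor}\label{C:mult}
Let $f\colon X\to Z$ be a contraction with $-K_X$ ample over $Z$, where $X$ is
$\epsilon$-lc of dimension $d$ and $F$-split over $Z$. Then every component of a
fibre over a codimension one point has multiplicity at most
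$1/\delta(d,\epsilon)$.
\end{cor}

The splitting and the $\epsilon$-lc condition may come from unrelated
boundaries. This gives our most general statement.

\begin{thm}\label{T:two}
For all $d\in\N$ and $\epsilon>0$ there is $\delta>0$ with the following
property. Let $(X,B)\to Z$ satisfy the first three conditions of Theorem
\ref{T:main}, and let $(X,\Delta)$ be any pair which is $F$-split over $Z$.
Whenever $E$ lies above $D$, we have
$$
\max\{a(E,X,B),\,a(E,X,\Delta)\}\ge\delta\, m(E/D).
$$
In particular, $t_D(X,\alpha B+(1-\alpha)\Delta)\ge\min\{\alpha,1-\alpha\}\,\delta$
for all rational $\alpha\in(0,1)$.
\end{thm}

Taking the toric boundary for $\Delta$ gives the statement of \cite{BC} for
ordinary pairs, now for every $\alpha$. Reduction modulo $p$ gives a new proof
of Conjecture \ref{conj} in characteristic zero, see \ref{S:zero}.

The proof requires a bound on the generic fibre, which we establish along the
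way. When $Z$ is a point it reads as follows.

\begin{thm}\label{T:fibre}
For all $d\in\N$ and $\epsilon>0$ there are $m,b\in\N$ and $\delta>0$ with the
following property. Let $(X,B)$ be a projective $d$-dimensional $\epsilon$-lc
pair with $X$ $F$-split, $-(K_X+B)$ semi-ample and $-K_X$ big. Then $|-jK_X|$ is
birational for all $j\ge m$, and $\vol(-K_X)\le b$. If $X$ is Fano, then
$(X,\delta M)$ is lc for all $0\le M\sim_\Q-K_X$.
\end{thm}

Two questions remain open here. The splitting is essential to the argument, so
we do not prove Conjecture \ref{conj} for arbitrary pairs in characteristic $p$.
We also say nothing about the moduli divisor, and hence do not claim that $Z$ is
$\delta$-lc.

The main step is Proposition \ref{P:round}. Starting from a real valuation with
very small log discrepancy, we round a multiple of it to integers on sections of
bounded degree. The splitting forces the rounded function to come from a prime
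divisor. To bound the generic fibre, we detect the directions in which $-K_X$ is
small (Proposition \ref{P:leaves}), produce a valuation along them (Lemma
\ref{L:peak}), and round again.

Several ideas have antecedents. Log discrepancies of arbitrary valuations were
defined through Frobenius by Canton \cite{Ca}. The link between splittings and
Abhyankar valuations is studied in \cite{DS,Da}. Proposition \ref{P:round} is in
the spirit of the quasi-monomiality problem of \cite{JM,Xu} and of the toric
approximation arguments of \cite{Bi21,Bi23}. Fibrations arising from base loci at
a general point go back to \cite{EKL,HK}. Playing small covering subvarieties
against the $\epsilon$-lc condition is the strategy of \cite[\S4]{Bi19}. We also
borrow the semigroup method of \cite{LM}, the use of the Frobenius trace in
\cite{MS}, and Berkovich's construction of multiplicative seminorms
\cite[Chapter 1]{Be}.

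\section{Preliminaries}

\subsection{Pairs and divisors}
A \emph{contraction} is a projective morphism with $f_*\cO_X=\cO_Z$. In a
\emph{pair} $(X,B)$ the variety $X$ is normal, $B\ge0$ is a $\Q$-divisor, and
$K_X+B$ is $\Q$-Cartier. The pair is \emph{$\epsilon$-lc} if
$a(E,X,B)\ge\epsilon$ for all prime divisors $E$ on normal birational models over
$X$. We always assume $\epsilon\le1$.

Valuations are trivial on $k$ and, unless otherwise specified, real. A valuation
of a function field is \emph{divisorial} if it is a positive multiple of $\ord_E$
for a prime divisor $E$ on some normal model. The restriction of $\ord_E$ to a
subfield containing $k$ is trivial or a positive integer multiple of some $\ord_D$.

\subsection{The Cartier operator}\label{S:cartier}
Let $X$ be a normal variety of dimension $d$, not necessarily proper, and put
$$
K=k(X),\qquad K_j=(\Omega^d_{K/k})^{\otimes-j},\qquad R_j=H^0(X,-jK_X)\subset K_j.
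$$
The ring $R=\bigoplus_{j\ge0}R_j$ depends only on the smooth locus of $X$. We
write $L_0=\Frac R_0$. Elements of graded rings are always taken homogeneous.
The letter $q$ denotes $p^e$, and $I<q$ means that the entries of the
multi-index $I$ lie in $[0,q-1]$. An additive map $\psi$ is
\emph{$q^{-1}$-linear} if $\psi(g^qf)=g\psi(f)$.

Let $x_1,\dots,x_d$ be a separating transcendence basis of $K$ and
$dx=dx_1\wedge\dots\wedge dx_d$. The iterated Cartier operator $C^e$ on $K_{-1}$
is $q^{-1}$-linear. It sends $(x_1\cdots x_d)^{q-1}dx$ to $dx$ and kills $x^Idx$
for the other $I<q$. By $q^{-1}$-linearity it extends to maps
$K_{qj-1}\to K_{j-1}$, and these preserve $R$. For $s\in K_{q-1}$ put
$$
\psi_s=C^e(s\,\cdot\,)\colon K\to K.
$$

A \emph{splitting} is an element $\sigma\in R_{q-1}$ with $\psi_\sigma(1)=1$.
Iterating $\psi_\sigma$ replaces $\sigma$ by a power of itself, so $q$ can be
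taken arbitrarily large. A pair $(X,\Delta)$ is \emph{$F$-split} if there is a
splitting with $\Div\sigma\ge(q-1)\Delta$. This is global sharp $F$-splitting in
the sense of \cite{SS}. The pair is \emph{$F$-split over $Z$} if this holds over
each member of an open cover of $Z$. The same terms applied to $X$ refer to
$(X,0)$. On a toric variety, $(dx/x_1\cdots x_d)^{1-p}$ splits the toric pair.

\subsection{Log discrepancies of valuations}
A \emph{graded valuation} $\nu$ is a real function on the nonzero elements of the
$K_j$ which is additive on products, ultrametric on each $K_j$, and zero on $k^*$.
It restricts to a valuation $v$ of $K$, and $v$ determines $\nu$ up to adding
$c\cdot\deg$. Define
$$
\ell(\nu)=\sup_{C^ef\ne0}\frac{\nu(f)-q\,\nu(C^ef)}{q-1}\in\R\cup\{\infty\}.
$$
If $\psi$ is $q^{-1}$-linear and $f'=\psi(f)\neq0$, then induction on $l$ gives
\begin{equation}\label{E:iterate}
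\psi^l\big((f/f')^{(q^l-1)/(q-1)}f'\big)=f'.
\end{equation}
Hence $\ell(\nu)$ is independent of $e$: iterating $C$ gives one inequality, and
\eqref{E:iterate} for $\psi=C$ gives the other. Since
$\ell(\nu+c\deg)=\ell(\nu)+c$, the number
$$
a_s(v)=\ell(\nu)-\nu(s)/j\qquad(0\ne s\in K_j,\ j>0)
$$
depends only on $v$. For $s\in K_{q-1}$ it is the least number such that
\begin{equation}\label{E:norm}
v(\psi_sf)\ge v(f)/q-(1-1/q)\,a_s(v)\qquad\text{for all }f\in K.
\end{equation}
In particular $a_\sigma\ge0$ for a splitting $\sigma$.

If $E$ is a prime divisor on a normal model $W$ and $\nu(s)$ is the order along
$E$ of $s$ as a rational section of $-jK_W$, then $\ell(\nu)=1$, as one sees in
local coordinates. So for $s\in R_j$ and $E$ over $X$,
$$
a_s(\ord_E)=a(E,X,\tfrac1j\Div s).
$$
For a nonempty set $\Sigma$ of nonzero elements of $R$ of positive degree, put
$a_\Sigma=\sup_{s\in\Sigma}a_s$. We write $a_R$ when $\Sigma$ consists of all
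such elements.

\subsection{Admissible degrees}\label{S:adm}
We call $m\ge 1$ \emph{admissible} if, for each $j\ge m$, the ratios of elements
of $R_j$ generate $K$. Suppose $m$ is admissible. Given $s\ne0$ of positive
degree, every large degree is that of a product $s^ls'$, where $s'$ belongs to a
fixed finite set of nonzero elements of $R$. The quotient
$\nu(s^ls')/\deg(s^ls')$ tends to $\nu(s)/\deg s$. We refer to this as
\emph{padding} $s$.

Together with $m$ we fix $0\ne h\in R_m$ and a separating transcendence basis
$x_1,\dots,x_d\in R_m/h$. Put $\beta=2d+3$.

\begin{lem}\label{L:expand}
Let $X$ be smooth. There is a nonzero $\theta\in R_{\beta m}$, divisible by $h$,
with the following properties. The $x_i$ are \'etale coordinates where
$\theta\ne0$. If $F\in K_{mq}$ and
$$
F/h^q=\sum_{I<q}c_I^qx^I,
$$
then $\theta c_I=C^e(FG_I)$ for some $G_I\in R$ of degree at most $\beta mq$. In
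particular, $\theta c_I\in R_{\beta m}$ if $F\in R$.
\end{lem}

\begin{proof}
The element $J=h^{d+1}dx$ is regular, because locally it is the Wronskian of
$h,hx_1,\dots,hx_d$. Choose $0\ne h'\in R_{m+1}$ and put $\theta=h^{d+1}Jh'$. Since
$c_I\,dx=C^e(Fh^{-q}x^{q-1-I}dx)$, we can take
$G_I=h'^qh^{(2d+1)q}x^{q-1-I}dx$.
\end{proof}

\subsection{Bounded subfields}
Let $m$ be admissible, let $L_0\subset L\subset K$ be a subfield, and let $r$ be
the transcendence degree of $K/L$. Write $LR_j$ for the $L$-span of $R_j$ in
$K_j$. We say that $L$ is \emph{$b$-bounded} if
\begin{itemize}
\item $\dim_LLR_{jm}\le bj^r$ for all $j\ge1$, and
\item there is a nonzero $\gamma\in R_{bm}$ with $\gamma\, C^e(LR)\subset LR$ for
all $e$.
\end{itemize}
The second condition is automatic for $L=L_0$.

\subsection{Three standard tools}\label{S:tools}
Let $G^*$ be an ultraproduct of fields $G_\iota$. Generators of an ideal
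$I^*\subset G^*[T_1,\dots,T_N]$ define ideals $I_\iota$ for almost all $\iota$.
By \cite{vDS}, if $I^*$ is prime then so are almost all $I_\iota$. A Gr\"obner
basis of $I^*$ gives one of $I_\iota$ for almost all $\iota$. Thus a finitely
generated domain over $G^*$ \emph{descends} to domains over $G_\iota$. Descent
preserves Hilbert functions, inclusions, degrees of extensions of fraction
fields, and the relations of any fixed degree.

By Gotzmann's theorem \cite{Go}, closed subschemes of $\PP^N$ with a given
Hilbert polynomial have $i$-regular ideal sheaves for a fixed $i$. So the special
fibre of a flat family of such subschemes over a discrete valuation ring is cut
out by the reductions of the equations of degree $i$ of the family.

By Khovanskii's theorem \cite{Kh}, if the differences of a finite set
$\Gamma\subset\Z^\rho$ generate $\Z^\rho$, then its $i$-fold sumset has
$\vol(\conv\Gamma)\,i^\rho+o(i^\rho)$ elements.

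\section{Proof of main results}

We first show how to replace a real valuation by a prime divisor.

\begin{prop}\label{P:round}
For all $d,b\in\N$ and $\epsilon>0$ there is $\delta>0$ with the following
property. Suppose that
\begin{itemize}
\item $X$ is smooth of dimension $d$ with a splitting $\sigma$, $m$ is
admissible, and $L$ is $b$-bounded;
\item $v$ is a valuation of $K$ which is trivial on $L$, or else $v$ is
divisorial, $v(L^*)=\Z$, and $L$ is algebraically closed in $K$;
\item $|v(f)|\ge1$ for some nonzero $f\in LR_{(b+\beta)m}/h^{b+\beta}$;
\item $a_\sigma(v)\le\delta$ and $a_\Sigma(v)\le\delta$.
\end{itemize}
Then there is a prime divisor $E$ on a model of $K$ such that
$a_\Sigma(\ord_E)<\epsilon$ and $\ord_E|_L$ is a positive multiple of $v|_L$.
\end{prop}

\begin{proof}
Suppose there are counterexamples indexed by $\iota\in\N$ with
$\delta_\iota\to0$. Fix a nonprincipal ultrafilter. We omit $\iota$, mark
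ultraproducts with a star, and understand statements to hold for almost all
$\iota$. A number is \emph{fixed} if it is independent of $\iota$. We may assume
that $r$ is fixed.

\emph{Step 1. Rounding.}
Put $S_j=LR_{jm}/h^j\subset K$. These spaces increase with $j$, and
$\binom{j+r}{r}\le\dim_LS_j\le bj^r$ for $j\ge1$.

Each $S_j$ has an orthogonal basis for $v$. This is clear if $v|_L$ is trivial.
Otherwise it suffices to see that $K\otimes_L\widehat L\to\widehat K$ is
injective. The source is a domain, because $\widehat L/L$ is separable and $L$ is
algebraically closed in $K$. The image has transcendence degree $r$ over
$\widehat L$, because $v$ is divisorial. So the kernel is zero.

The values of $v$ on $S_j\setminus0$ therefore fall into at most $bj^r$ classes
modulo $\Z$. By Dirichlet's theorem, after replacing $v$ by a positive integer
multiple, there is $\eta=\eta_\iota\to0$ such that
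\begin{itemize}
\item $a_\sigma(v)\le\eta$ and $a_\Sigma(v)\le\eta$, and
\item for each fixed $j$, all values of $v$ on $S_j\setminus0$ are within $\eta$
of $\Z$.
\end{itemize}

Adjoin a variable $u$ and extend $v$ by $v(\sum f_iu^i)=\min(v(f_i)+i)$. Extend
each $\psi_s$ to $K(u)$ by $\psi_s(\sum f_iu^i)=\sum\psi_s(f_{qi})u^i$ and
$q^{-1}$-linearity. Inequality \eqref{E:norm} persists. The valuation ring $\cO$
of $L(u)$ is discrete with uniformiser $u$. Its residue field $G_0$ is a
function field over $k$. From now on $S_j$ denotes the $L(u)$-span of the former
$S_j$. Dividing $\gamma$ by $h^b$ and by a power of $u$, we obtain
$\gamma\in S_b$ with $|v(\gamma)|\le\eta$ and
\begin{equation}\label{E:degree}
\gamma\,\psi_s(S_{qj})\subset S_{j+b}\qquad\text{for all }s\in R_{q-1}.
\end{equation}

For fixed $j$, the set $\cS_j=\{f\in S_j\mid v(f)>-1/2\}$ is an $\cO$-lattice in
$S_j$. Put $\bar S_j=\cS_j/u\cS_j$. Rounding $v$ to the nearest integer is
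additive on products of fixed degree. Hence $\bar S^*=\bigcup_j\bar S_j^*$ is a
filtered domain over $G_0^*$, and $\dim\bar S_j^*=\dim S_j$.

\emph{Step 2. Reduction of the splitting.}
Fix $j,n\in\N$. Let $A$ be the descent of the algebra generated by $\bar S_j^*$.
Let $A_i\subset A$ be spanned by the products of elements of
$\bar S_{j_1},\dots,\bar S_{j_l}$, where $1\le j_\alpha\le j$ and
$\sum j_\alpha\le i$. We claim that there is a domain $A'$ containing $A$ and
$\bar S_{n+b+1}$ such that, for infinitely many $q$, there is a nonzero
$q^{-1}$-linear map
\begin{equation}\label{E:phi}
\bar\phi\colon A\to A'\qquad\text{with}\qquad\bar\phi(A_{nq})\subset\bar S_{n+b+1}.
\end{equation}

Let $f=(f_1,\dots,f_N)$ be a basis of $\cS_j$ and put $n'=N+n+1$. Let $A'$ be the
descent of the algebra generated by $\bar S^*_{n'j+b}$. Let $\phi$ be an iterate
of $\psi_\sigma$, of large level $q$. If $H\in\cO[T_1,\dots,T_N]$ has degree at
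most $n'q$, then \eqref{E:norm} and \eqref{E:degree} show that $\gamma\phi(H(f))$
lies in $S_{n'j+b}$ and has value at least $-(n'+2)\eta$. So it lies in
$\cS_{n'j+b}$. Define a $q^{-1}$-linear map $\Phi\colon\cO[T]\to A'$ by
$$
\Phi(\lambda T^{qJ+I})=\bar f^J\cdot\overline{\gamma\phi(\lambda f^I)}
\qquad(\lambda\in\cO,\ I<q).
$$
For $\deg H\le n'q$ we have $\Phi(H)=\overline{\gamma\phi(H(f))}$, since this
identity only involves relations of fixed degree in $A'$. In particular
$\Phi(1)=\bar\gamma\ne0$.

The kernel of $\cO[T]\to A$ is generated by finitely many polynomials $H_\alpha$
of degree at most a fixed $n_0\ge1$, one of which is $u$. They satisfy
$v(H_\alpha(f))\ge1/2$. Put $l=\lfloor q/(jn_0)\rfloor$. A product $H$ of at most
$l$ of them has $\deg H\le q$ and $H(f)\in S_q$. If there are exactly $l$
factors, then
$$
v\big(\gamma\phi(H(f)\lambda f^I)\big)\ge\frac{l}{2q}-(N+2)\eta>\eta
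\qquad(\lambda\in\cO,\ I<q),
$$
so $\Phi(H\,\cdot\,)=0$. Now take a product $H$ with as many factors as possible
such that $\Phi(H\,\cdot\,)\ne0$. This map kills the kernel of $\cO[T]\to A$, so
it induces a nonzero map $\bar\phi$ on $A$. An element of $A_{nq}$ is represented
by a polynomial $H'$ with $\deg H'\le nq$ and $H'(f)\in S_{nq}$. So
\eqref{E:phi} follows from \eqref{E:degree}.

\emph{Step 3. The field $\Frac\bar S^*$ is finitely generated.}
Its transcendence degree $\rho$ over $G_0^*$ is at most $r$, by the growth of
$\bar S_j^*$. Choose a transcendence basis $y=(y_1,\dots,y_\rho)$ in some
$\bar S_a^*$. Apply Step 2 with any $j\ge a$ and with $n=\rho a+1$. Put
$G=\Frac A$ and extend $\bar\phi$ to $G\to\Frac A'$.

Choose a basis $g_\alpha\in A$ of $G$ over $G_0(y)$. The elements
$\lambda y^Ig_\alpha$, with $\lambda\in G_0$ and $I<q$, span $G$ over
$G_0(y)^q$. They lie in $A_{nq}$ when $q$ is large. Thus $\bar\phi(G)$ is
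contained in the $G_0(y)$-span of $\bar S_{n+b+1}$. But $\bar\phi(G)$ is a nonzero
$G$-vector space. Therefore
$$
[G:G_0(y)]\le\dim\bar S_{\rho a+b+2}.
$$
The right side is independent of $j$, which proves the assertion. Increase $a$ so
that $\bar S_a^*$ generates $\Frac\bar S^*$, and put $N_0=\dim\bar S_a$.

\emph{Step 4. Almost all the volume survives reduction.}
Let $W_j$ and $\bar W_j$ be the descents of the projective varieties defined by
the linear systems $S_j^*$ and $\bar S_j^*$. The variety $W_j$ has dimension $r$
and contains the variety defined by $S_j$, so it equals that variety.

Apply Step 2 with $j\ge a$ and $n=N_0a+1$. The field $G$ has a basis over $G^q$
consisting of $q^\rho[G_0:G_0^q]$ elements $g_\alpha\in A_{N_0aq}$. The map
$f\mapsto(\bar\phi(fg_\alpha))_\alpha$ is injective on $A_q$, because
$\bar\phi\neq0$. Comparing dimensions gives
$\dim_{G_0}A_q\le q^\rho\dim\bar S_{n+b+1}$. Letting $q\to\infty$, we see that
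$\deg\bar W_j/j^\rho$ is bounded independently of $j$.

A flag at a regular closed point of a model gives a valuation $\operatorname{val}$
of $\Frac\bar S^*$ over $G_0^*$ with value group $\Z^\rho$. Its residue field has
some finite degree $n_1$ over $G_0^*$. Put
$\Gamma_j=\operatorname{val}(\bar S_j^*\setminus0)$, and let $\Pi$ be the closed
convex hull of $\bigcup\Gamma_j/j$. For large $j$, the differences of $\Gamma_j$
generate $\Z^\rho$, and $\bar S_j^*$ contains $n_1$ elements of equal value with
independent leading terms. Khovanskii's theorem then gives
$$
\deg\bar W_j\ge\rho!\,n_1\vol(\conv\Gamma_j).
$$
So $\Pi$ has finite volume. It has nonempty interior, hence is bounded.
Consequently
$$
\dim S_j\le n_1\,\#(j\Pi\cap\Z^\rho)=n_1\vol(\Pi)j^\rho+o(j^\rho).
$$
This forces $\rho=r$ and $\deg W_j\le r!\,n_1\vol(\Pi)j^r$. We can therefore fix a
sufficiently divisible $M\ge N_0a+b+\beta$ with
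$$
2\deg\bar W_M>\deg W_M.
$$

\emph{Step 5. The divisor.}
Let $\mathcal W$ be the closure of $W_M$ in $\PP(\cS_M)$. It is flat over $\cO$
and has fixed Hilbert polynomial. An equation of $\mathcal W$ of fixed degree
reduces to a relation in $\bar S^*$. By \ref{S:tools}, $\bar W_M$ is thus
contained in the special fibre of $\mathcal W$. It is a component, and by Step 4
its multiplicity is one. So the local ring $\cO'$ of $\mathcal W$ along $\bar W_M$
is a discrete valuation ring with uniformiser $u$.

The valuation $v'$ of $\cO'$ is divisorial on $K(u)$ and vanishes on
$\cS_M\setminus u\cS_M$. Hence $|v'-v|\le\eta$ on $S_M\setminus 0$, and $v'=v$ on
$L$. By the third hypothesis $v'|_K$ is nontrivial. It is therefore a positive
integer multiple of some $\ord_E$.

Let $f=(f_1,\dots,f_{N_0})$ now be a basis of $\cS_a$. Its reduction generates
the residue field of $\cO'$ over $G_0$. By Nakayama's lemma, $\cO'$ is spanned
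over $(\cO')^q$ by the $\lambda f^I$ with $\lambda\in\cO$ and $I<q$. Let
$s\in R_{q-1}$, for any $q$, and let $i\in\Z$. Then
$\gamma\psi_s(u^i\lambda f^I)\in S_M$, so
$$
v'\big(\psi_s(u^i\lambda f^I)\big)\ge v\big(\psi_s(u^i\lambda f^I)\big)-2\eta
\ge\frac iq-\Big(1-\frac1q\Big)a_s(v)-(N_0+2)\eta.
$$
The same lower bound holds for $v'$ on all of $\psi_s(u^i\cO')$. By \eqref{E:norm},
$$
a_s(v'|_K)\le a_s(v)+2(N_0+2)\eta.
$$
By padding, this holds for every nonzero $s\in R$ of positive degree. Thus
$a_\Sigma(v'|_K)\le(2N_0+5)\eta<\epsilon$, and so $a_\Sigma(\ord_E)<\epsilon$.
This is a contradiction.
\end{proof}

Call a smooth variety \emph{$\epsilon$-split} if it has a splitting and an
admissible degree, and $a_R(\ord_E)\ge\epsilon$ whenever $\ord_E$ is trivial on
$L_0$. For a graded valuation $\nu$ trivial on $L$, let $\nu^-$ and $\nu^+$ be the
infimum and supremum of $\nu(s)/\deg s$ over the nonzero $s\in LR$ of positive
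degree. Note that $a_R(v)=\ell(\nu)-\nu^-$.

\begin{lem}\label{L:alpha}
For all $d,b\in\N$ and $\epsilon>0$ there is $\delta_b\in(0,1]$ such that
$$
\ell(\nu)-\nu^-\ge\delta_b\,m\,(\nu^+-\nu^-)
$$
whenever $X$ is $\epsilon$-split of dimension $d$, $m$ is admissible, $L$ is
$b$-bounded, and $\nu$ is trivial on $L$.
\end{lem}

\begin{proof}
Normalise $\nu$ by $\nu(h)=0$, so that $\nu^-\le0$. Let $\mu$ be the maximum of
$|\nu|$ on the nonzero elements of the finite-dimensional space
$LR_{(b+\beta)m}$. Since $0\le a_\sigma\le a_R$, Proposition \ref{P:round} gives
$a_R(v)\ge\delta\mu$.

Let $0\ne F\in LR_{mq}$ and use Lemma \ref{L:expand}. We have
$\gamma\theta c_I\in LR_{(b+\beta)m}$. So $\nu(c_I)\ge-2\mu$, and
$\nu(F)\ge-(d+2)q\mu$. Padding gives $m\nu^-\ge-(d+2)\mu$.
For an index with $c_I\ne0$ we also have
$$
2q\mu\ge q\,\nu(\theta c_I)\ge\nu(F)+\nu(G_I)-(q-1)\ell(\nu),
$$
and $\nu(G_I)\ge-\beta(d+2)q\mu$. Since $\ell(\nu)\le a_R(v)$, padding gives
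$$
m\nu^+\le(2+\beta(d+2))\mu+a_R(v).
$$
The lemma follows from these three estimates.
\end{proof}

Next we find a bounded subfield $L$ on which $-K_X$ is very positive, in the sense
of Frobenius. No splitting or assumption on singularities is needed for this.

\begin{prop}\label{P:leaves}
For every $d\in\N$ and every function $\tau\colon\N\to(0,1)$ there is $b_0$ with
the following property. Let $X$ be smooth of dimension $d$ and let $m$ be
admissible. Then there are $b\le b_0$, a $b$-bounded subfield $L$, a power $q>m+2$
of $p$, an integer $0\le i\le\tau(b)mq$, and a nonzero $s_0\in K_i$ such that
\begin{equation}\label{E:span}
Ls_0\subset L^qR_i.
\end{equation}
If $K/L$ is algebraic, then $L=K$.
\end{prop}

\begin{proof}
\emph{Step 1. Base loci.}
Let $k'\supset K$ be algebraically closed of infinite transcendence degree. Put
$V=R_{\beta m}$ and $U=X\setminus\Div\theta$. For $P\in U(k')$ and an integer
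$\Lambda\ge\beta$, let $V_\Lambda(P)\subset V\otimes k'$ consist of the sections
of order at least $\Lambda$ at $P$. Let $\fw_\Lambda(P)$ be their base ideal on
$U_{k'}$, and $Y_\Lambda(P)$ its zero set. For $f\in R_{jm}\otimes k'$ and an
integer $\lambda\ge j$ we claim that
\begin{equation}\label{E:order}
\ord_Pf>(\Lambda+d)\lambda\quad\Longrightarrow\quad
f\in\overline{\fw_\Lambda(P)^\lambda},
\end{equation}
where the bar denotes integral closure.

Put $l=\lfloor q/\lambda\rfloor$ and apply Lemma \ref{L:expand} over $k'$ to
$F=f^lh^{q-jl}$. Rewrite the expansion in the monomials $(x-x(P))^I$. Its
coefficients $c_I$ still lie in $(V\otimes k')/\theta$, and
$\ord_PF=\min(q\ord_Pc_I+|I|)$. For large $q$ all $\theta c_I$ thus belong to
$V_\Lambda(P)$. So $f^l\in\fw_\Lambda(P)^q$, which proves \eqref{E:order}.

In particular, if $\Lambda'>(\Lambda+d)\Lambda$, then
\begin{equation}\label{E:trans}
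P'\in Y_\Lambda(P)\quad\Longrightarrow\quad Y_\Lambda(P')\subset Y_{\Lambda'}(P).
\end{equation}

\emph{Step 2. Leaves.}
Let $P$ be the generic point given by $K\subset k'$. The number
$\dim_PY_\Lambda(P)$ is nondecreasing in $\Lambda$ and at most $d$. Prescribe any
function $\Lambda\mapsto\Lambda'>(\Lambda+d)\Lambda$. Among the first $d+1$ terms
of its orbit starting at $\beta$ there is a $\Lambda$ with
$$
\dim_PY_\Lambda(P)=\dim_PY_{\Lambda'}(P)=:r.
$$
Below, \emph{bounded} means bounded in terms of $d$ and $\Lambda$ only. The
number $b$ will be bounded, and the function will be chosen in Step 5.

Let $Y$ be an $r$-dimensional component of $Y_\Lambda(P)$ through $P$. Let $P'$
be a generic point of $Y$ over $\overline K$. It is generic in $X$ over $k$. Let
$Y'$ be any $r$-dimensional component of $Y_\Lambda(P')$ through $P'$. The Zariski
closure of $Y'$ over $\overline K$ is irreducible and contains $Y$. By
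\eqref{E:trans} it lies in $Y_{\Lambda'}(P)$. So it equals $Y$, and $Y'=Y$. Thus
each generic point determines a unique such component, and $P,P'$ determine the
same one. The field $L_0$ is constant on $Y$, because
$(z-z(P))^\Lambda\theta\in V_\Lambda(P)$ for $z\in R_0$.

Let $(O,\fn)$ be the local ring of $U_{k'}$ along $Y$. It is regular of dimension
$d-r$. Both $\fw=\fw_\Lambda(P)O$ and $\fw'=\fw_{\Lambda'}(P)O$ are $\fn$-primary.

\emph{Step 3. Equations of $Y$.}
Say that an element of $K$ has \emph{bounded height} if it is a ratio of two
elements of $R_{jm}$ with $j$ bounded. A bounded number of field operations
preserves this property. So does taking a Taylor coefficient of bounded order in
$x$ at $P$. Indeed, a first derivative is a ratio of Wronskians, and iteration
handles orders less than $p$. Otherwise $p$ is bounded, and we use Lemma
\ref{L:expand} with a bounded $q$ exceeding the order.

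Choose $f_\alpha\in V$ whose jets of order $<\Lambda$ at $P$ form a basis of the
space of all such jets of $V\otimes k'$. For each $f\in V$, Cramer's rule gives
$c_\alpha\in K$ of bounded height with $f-\sum c_\alpha(P)f_\alpha\in V_\Lambda(P)$.
Applying this to $d-r$ general elements of $V$, we obtain $g_1,\dots,g_{d-r}$
generating a reduction of $\fw$.

The restriction of $V\otimes k'$ to $Y$ is finite-dimensional. Choose general
$y_0,\dots,y_r\in V$, so that they have no common zero on the closure of the image
of $Y$ under this linear system. Let $y\in V$ be arbitrary. Consider sums
$$
\sum_{|I|<\lambda}g^Iy_0^{\lambda-|I|}H_I(y_0,\dots,y_r,y),
$$
where the $H_I$ are forms of degree $\lambda$. The number of coefficients grows
like $\lambda^{d+1}$. Vanishing to order $>2\beta\lambda(\Lambda+d)$ at $P$ imposes
$O(\lambda^d)$ linear conditions. So for a bounded $\lambda$ there is a
nontrivial solution with coefficients in $K$ of bounded height. By
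\eqref{E:order} the sum lies in $\overline{\fw^\lambda}$. Since the $g_i$ form a
regular sequence, its part with the smallest occurring $|I|$ is nilpotent in
$\operatorname{gr}_{(g)}O$, a polynomial ring over $O/(g)$. Hence some nonzero
form $H_I$ vanishes on $Y$.

Let $H_y\in K[T_0,\dots,T_r,T]$ be an irreducible factor of this form which
vanishes on $Y$. By Step 2, $Y$ is stable under automorphisms of $k'/K$. So $H_y$
is a power of the equation of the image of $Y$ in $\PP^{r+1}$, and we normalise
it to be monic in $T$. Its degree is at most $\lambda$. Its coefficients have
bounded height, by Gauss's lemma at each prime divisor of $X$. They are constant
on $Y$, because $P$ and $P'$ determine the same $Y$.

\emph{Step 4. The field $L$.}
Let $L$ be the separable closure in $K$ of the field generated by $L_0$ and the
coefficients of all the $H_y$. It is constant on $Y$, and
$H_y(y_0,\dots,y_r,y)=0$ on $X$. Hence $K/L$ has transcendence degree $r$, and
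its geometric generic fibre is irreducible, with reduction birational to $Y$.

Every element of $V/y_0$ has degree at most $\lambda$ over
$L(y_1/y_0,\dots,y_r/y_0)$. So the separable degree of $K$ over this field is at
most $\lambda$, and the inseparable degree is at most $\lambda^d$. The total
degree $N$ is therefore bounded.

Let $f\in LR_{jm}$ and $f'=(f/h^j)(\theta/y_0)^j(h^\beta/y_0)^{dj}$. For every
valuation $v$ of $K$ trivial on $L$,
$$
v(f')\ge(d+1)j\min_{0\le a\le r}v(y_a/y_0).
$$
For $f\in R_{jm}$ this follows by applying Lemma \ref{L:expand} to high powers of
$f$, since the $H_y$ are monic. The general case follows by linearity. Thus $f'$
lies in the integral closure $A$ of $L[y_1/y_0,\dots,y_r/y_0]$ in $K$, and its
norm is a polynomial of degree at most $N(d+1)j$. Let $\mathfrak a$ be the ideal of
an $L$-point of affine space at which $A$ is locally free. If
$f'\in\mathfrak a^{(d+1)j+1}A$, its norm must be zero. Therefore
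$$
\dim_LLR_{jm}\le N\binom{(d+1)j+r}{r}.
$$

The field $L$ has a separating transcendence basis $z_1,\dots,z_{d-r}$ of bounded
height. Let $\gamma$ be the product of their denominators. Then
$L=\bigoplus_{I<q}L^qz^I$ and $\gamma^qz^I\in R$, so $\gamma C^e(LR)\subset LR$.
After multiplying $\gamma$ by a power of $h$, we find that $L$ is $b$-bounded for a
bounded $b$. If $r=0$, then $H_y=T-(y/y_0)T_0$, so $L=K$.

\emph{Step 5. The element $s_0$.}
Let $\fm\subset O$ be generated by the $\zeta_a=z_a-z_a(P)$. The length of $O/\fm$
is at most $N$, so $\fn^{Ndq}\subset\fm^{[q]}$. By \eqref{E:order},
$\fw'\subset\fn^{\lambda'}$ where
$\lambda'=\lfloor(\Lambda'-1)/(\Lambda+d)\rfloor$.

Take a product of as many elements of $V_{\Lambda'}(P)$ as possible which is not
in $\fm^{[q]}$. It has at most $Ndq/\lambda'$ factors. Multiply it by elements
$\gamma\zeta_a$ for as long as it stays outside $\fm^{[q]}$. The number of these
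further factors is less than any $l$ with $\fm^l\subset\fw'$, independently of $q$.
We obtain $s\in R_i\otimes k'$ whose class in $O/\fm^{[q]}$ is nonzero and killed
by $\fm$. Choose $\Lambda'$ so that $\beta Nd/\lambda'<\tau(b)$. Then
$i\le\tau(b)mq$ for large $q$.

The ring $K\otimes_{L^q}k'$ has a unique associated prime, and its localisation
there is $O/\fm^{[q]}$. So the image of $s$ in $K_i\otimes_{L^q}k'$ is nonzero and
killed by all $\zeta_a$. Apply a suitable $L$-linear map $k'\to L$ to the second
factor. We get a nonzero element of $(L^qR_i)\otimes_{L^q}L$ killed by all
$\zeta_a$. Since $K\otimes_{L^q}L=K[\zeta]/(\zeta_1^q,\dots,\zeta_{d-r}^q)$, it equals
$$
s_0\prod_a\zeta_a^{q-1}=\sum_{I<q}s_0z^{q-1-I}\otimes z^I
$$
for some nonzero $s_0\in K_i$. Hence $s_0z^I\in L^qR_i$ for all $I<q$, which is
\eqref{E:span}.
\end{proof}

Property \eqref{E:span} allows us to replace a valuation by one that is trivial
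on $L$. Keep the notation of Proposition \ref{P:leaves} and put $t=i/q$, so that
$t\le\tau(b)m$. Let $w$ be an integer-valued graded valuation with $\ell(w)\le d$.
Assume that $0\le w(s)\le c\deg s$ for all nonzero $s\in R$ and some constant $c$.
For $f\in LR_j$, let $\chi_0(f)$ be the supremum of those $\lambda$ for which $f$ is
an $L$-linear combination of elements $s\in R_j$ with $w(s)\ge\lambda$. For any
function $\chi$ with $\chi(ff')\ge\chi(f)+\chi(f')$, write
$\hat\chi(f)=\lim\chi(f^l)/l$.

\begin{lem}\label{L:peak}
For every nonzero $g\in s_0\theta\cdot LR$ there is a graded valuation $\nu$,
trivial on $L$, such that $\nu\ge w$ on $R$, $\nu(g)=\hat\chi_0(g)$, and
$\ell(\nu)$ is finite with
$$
\ell(\nu)\le2d+2t\,\nu^+.
$$
\end{lem}

\begin{proof}
Put $\psi=C^e(s_0\,\cdot\,)$, in the degrees where it is defined. By
\eqref{E:span}, for $\lambda\in L$ and $s\in R$, the element $\psi(\lambda s)$ is an
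$L$-linear combination of elements $C^e(s's)$ with $s'\in R_i$. So $\psi$
preserves $LR$, and $\chi=\chi_0$ satisfies
\begin{equation}\label{E:axioms}
\begin{gathered}
\chi(1)=0,\qquad\chi(f+f')\ge\min\{\chi(f),\chi(f')\},\\
\chi(ff')\ge\chi(f)+\chi(f'),\qquad\chi(\psi f)\ge\chi(f)/q-d.
\end{gathered}
\end{equation}
Consider all $[0,\infty]$-valued functions on $LR$ satisfying \eqref{E:axioms}.
There are two operations on them, neither of which decreases any value.

The first is $\chi\mapsto\hat\chi$. Only the last condition needs proof. Let
$f'=\psi f\ne 0$, $Q=q^l$ and $a=(Q-1)/(q-1)$. By \eqref{E:iterate},
$f'^2=\psi^l(f^af'^{\,Q+1-a})$. Letting $l\to\infty$ gives
$$
2\hat\chi(f')\ge\chi(f'^2)\ge\frac{\hat\chi(f)+(q-2)\hat\chi(f')-qd}{q-1},
$$
and so $\hat\chi(f')\ge\hat\chi(f)/q-d$.

The second applies when $\chi=\hat\chi$ and $\chi(g')<\infty$. It replaces $\chi$ by
$$
f\longmapsto\lim_l\big(\chi(fg'^l)-l\chi(g')\big).
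$$
This preserves \eqref{E:axioms}, because $\psi(fg'^{ql})=g'^l\psi(f)$.

Applying the second operation to $\hat\chi_0$ and $g$ gives a function
$\chi\ge\chi_0$ satisfying \eqref{E:axioms} and
$\chi(fg)=\chi(f)+\hat\chi_0(g)$ for all $f$. By Zorn's lemma there is a maximal
such function $\nu$. Both operations fix it, so it is additive on products. It is
nonnegative on $L^*$, hence trivial on $L$.

The prime ideal $\mathfrak q=\{\nu=\infty\}$ is stable under $\psi$ and contains none
of $s_0,\theta,h$. We show that it is zero. Let $A$ be the finitely generated
$L$-algebra generated by the $x_a$ and by $LR_{i+\beta m}/(s_0\theta)$. Let
$\mathfrak p\subset A$ be the prime induced by $\mathfrak q$. If $\mathfrak q\ne0$,
it contains some $f\ne0$ of degree $jm$. Expand $F=fh^{Q-j}$ by Lemma
\ref{L:expand} at level $Q=q^l$. Then
$$
s_0\theta c_I=\psi^l(s_0^{Q-a}FG_I)\in\mathfrak q,
$$
so $c_I\in\mathfrak p$. Thus $f/h^j\in\mathfrak p^Q$ for all large $l$, contrary to
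Krull's intersection theorem.

So $\nu$ extends to a graded valuation. The last inequality of \eqref{E:axioms}
extends to fractions by $q^{-1}$-linearity, and says that
$(1-1/q)\ell(\nu)\le d+\nu(s_0)/q$. Finally, $\nu(s_0)\le i\nu^+$.
\end{proof}

We now bound the admissible degree, and then the volume.

\begin{prop}\label{P:bir}
For all $d\in\N$ and $\epsilon>0$ there is an $m$ which is admissible for every
$\epsilon$-split variety of dimension $d$.
\end{prop}

\begin{proof}
\emph{Step 1.} First assume that some $s_1\in R_1$ has divisor $2S$ with $S$
prime. Let $m$ be the least admissible degree. Put $\xi_b=1/(4\,d!\,b)$ and apply
Proposition \ref{P:leaves} with $\tau(b)=\delta_b\xi_b/8$.

Suppose $L=K$. By \eqref{E:span}, $R_i$ contains a basis $(f_\alpha)$ of $K_i$
over $K^q$. Let $j\ge2t$ be a positive integer, and let $K'$ be the field
generated by the ratios of $R_j$. Put $i'=q(j+1)-1-2i$, so that $i'\ge m$. For
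nonzero $f\in R_{i'}$ the matrix $M_f=(C^e(ff_\alpha f_{\alpha'}))$ is invertible
and has entries in $R_j$. Taking $q$-th powers of the entries of $M_fM_{f'}^{-1}$
gives the matrix of multiplication by $f/f'$ over $K^q$. That matrix has entries
in $(K')^q$, and its $q$-th power is the scalar $(f/f')^q$. So $f/f'\in K'$, and
$K'=K$. By minimality $m\le2t+1\le m/4+1$, so $m=1$.

Suppose $r\ge1$. Let $w$ be the order of vanishing along $S$. An element
$s\in R_j$ with $w(s)\ge2a$ is divisible by $s_1^a$. Hence the subspace of $LR_j$
on which $\chi_0\ge(2-\xi_b)j$ has dimension at most $b(\xi_bj/m+2)^r$.

Choose $y_0,\dots,y_r\in R_m$ with $y_1/y_0,\dots,y_r/y_0$ algebraically
independent over $L$. Choose $l$ with $lm\ge\deg(s_0\theta)$, and consider the
finitely many elements $g=s_0\theta y^I$ with $|I|=l$. Suppose all of them satisfy
$\hat\chi_0(g)>(2-\xi_b)\deg g$. For large $N$, their $N$-fold products then lie in
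one of the subspaces above, with $j\le2Nlm$. This gives
$$
\binom{Nl+r}{r}\le b(2\xi_bNl+2)^r,
$$
which is false for large $N$. So some $g$ has $\hat\chi_0(g)\le(2-\xi_b)\deg g$.

Apply Lemma \ref{L:peak} to this $g$. Then $0\le\nu^-\le2-\xi_b$, while
$\nu^+\ge w(s_1)=2$. By Lemma \ref{L:alpha}, $\nu^+$ is finite and
$$
\tfrac12\delta_b\xi_b\,m\,\nu^+\le\delta_b\,m(\nu^+-\nu^-)\le\ell(\nu)\le(d+2t)\nu^+.
$$
As $2t\le\delta_b\xi_bm/4$, we get $m\le4d/(\delta_b\xi_b)$. This is bounded
because $b\le b_0$.

\emph{Step 2.} In general, let $\widetilde X\to X$ be the $\PP^1$-bundle obtained
by adding a section $S$ at infinity to the total space of $\omega_X$. Elements of
$K_j$ are rational functions on $\widetilde X$. If $\omega$ is a nonzero rational
top form on $X$ and $y$ is the function $\omega^{-1}$, then
$\varpi=\omega\wedge dy$ has divisor $-2S$. So the anticanonical ring of
$\widetilde X$ is given by
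$$
\widetilde R_j=\Big(\bigoplus_{a\le2j}R_a\Big)\varpi^{-j}.
$$
In particular $\widetilde X$ has an admissible degree. For $s\in R_{q-1}$, the
operator attached to $s\varpi^{1-q}$ restricts to $\psi_s$ on $K$. So
$\sigma\varpi^{1-q}$ is a splitting. By \eqref{E:norm} and padding, we also have
$a_{\widetilde R}(v)\ge a_R(v|_K)$.

Let $\ord_E$ be trivial on $L_0$. If it is nontrivial on $K$, this inequality
gives $a_{\widetilde R}(\ord_E)\ge\epsilon$. Otherwise $E$ is a divisor on
$\widetilde X$ dominating $X$. It is not a fixed component of $\widetilde R_j$ for
large $j$, so $a_{\widetilde R}(\ord_E)=1$. Thus $\widetilde X$ is $\epsilon$-split.

By Step 1, $K(y)$ is generated by the elements of the $R_a$ with $a\le n$, for some
$n$ depending only on $d,\epsilon$. The degrees which occur have greatest common
divisor one, so $R_a\ne0$ for all $a\ge n^2$. Choose nonzero $h_1\in R_{n^2}$ and
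$h_2\in R_{n^2+1}$. Then $K$ is generated by the functions $sh_1^a/h_2^a$ with
$s\in R_a$ and $a\le n$. Hence $n(n^2+1)+n^2$ is admissible for $X$.
\end{proof}

\begin{prop}\label{P:vol}
Let $m=m(d,\epsilon)$ be as in Proposition \ref{P:bir}. There is $b'=b'(d,\epsilon)$
with the following property. If $X\to Z$ is a contraction of normal varieties, $Z$
is affine, and the smooth locus of $X$ is $\epsilon$-split of dimension $d$, then
$L_0=k(Z)$ is $b'$-bounded.
\end{prop}

\begin{proof}
The operator $\psi_\sigma$ preserves $R_0$, hence $L_0$. So
$(\lambda,\lambda')\mapsto\psi_\sigma(\lambda\lambda')^q$ is a perfect pairing on
$L_0$ over $L_0^q$. Let $(\lambda_a)$ and $(\lambda_a')$ be dual bases. If
$\sum f_a^q\lambda_a=0$ with $f_a\in K$, then applying
$\psi_\sigma(\lambda_a'\,\cdot\,)$ gives $f_a=0$. Thus $K/L_0$ is separable.

An \'etale base change of $Z$ preserves the hypotheses and the numbers
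$\dim_{L_0}L_0R_j$. So we may assume that the generic fibre has a smooth
$L_0$-rational point. Let $w$ be the order of vanishing at this point. Then
$\ell(w)=r_0:=\dim X-\dim Z$. Since the generic fibre is projective, $w$ is bounded
on $R$ by a multiple of the degree.

Apply Proposition \ref{P:leaves} with $\tau(b)=\delta_b/(4m)$, and then Lemma
\ref{L:peak} with $g=s_0\theta$. Since $\nu^-\ge0$, Lemma \ref{L:alpha} shows that
$\nu^+$ is finite and
$$
\delta_b\nu^+\le\ell(\nu)\le2d+\tfrac12\delta_b\nu^+.
$$
So $w(s)\le4dj/\delta_b$ for all nonzero $s\in R_j$. Counting jets at the rational
point gives
$$
\dim_{L_0}L_0R_j\le(4dj/\delta_b+1)^{r_0}.
$$
As $b\le b_0$, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:two}]
Replace $Z$ by an affine neighbourhood of the generic point of the centre of $D$,
over which there is a splitting $\sigma$ with $\Div\sigma\ge(q-1)\Delta$. Let
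$\Sigma$ consist of the nonzero $s\in R_j$, $j>0$, with $\Div s\ge jB$. Since
$-(K_X+B)$ is semi-ample, every prime divisor $E'$ over $X$ satisfies
$$
a_\Sigma(\ord_{E'})=a(E',X,B)\ge\epsilon,\qquad
a_\sigma(\ord_{E'})\le a(E',X,\Delta).
$$
Bigness of $-K_X$ over $Z$ gives an admissible degree. So the smooth locus of $X$
is $\epsilon$-split. By Propositions \ref{P:bir} and \ref{P:vol}, $L_0=k(Z)$ is
$b'$-bounded with $b'=b'(d,\epsilon)$.

Let $\delta$ be given by Proposition \ref{P:round} for $d,b',\epsilon$. Put
$v=\ord_E/m(E/D)$. Then $v(L_0^*)=\Z$, and a uniformiser of $D$ has value $1$. If
the asserted inequality fails, then $a_\sigma(v)$ and $a_\Sigma(v)$ are both less
than $\delta$. Proposition \ref{P:round} then gives a prime divisor $E'$ above $D$
with $a_\Sigma(\ord_{E'})<\epsilon$. By properness of $f$ it has a centre on $X$,
a contradiction.

The last assertion follows because log discrepancies are affine in the boundary,
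and both pairs are lc.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Take $\Delta=B$ in Theorem \ref{T:two}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:mult}]
Take $B=0$ in Theorem \ref{T:main}. A component $E$ of the fibre over the generic
point of $D$ has $a(E,X,0)=1$ and multiplicity $m(E/D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:fibre}]
As in the proof of Theorem \ref{T:two}, the smooth locus of $X$ is
$\epsilon$-split. The first two assertions follow from Propositions \ref{P:bir}
and \ref{P:vol}. Suppose $X$ is Fano, let $E$ be a prime divisor over $X$, and put
$\nu(s)=\ord_E(\Div s)$. Then $\nu^-=0$ and $\ell(\nu)=a(E,X,0)$. Lemma
\ref{L:alpha} with $L=k$ gives $a(E,X,0)\ge\delta_{b'}\ord_EM$ for all
$0\le M\sim_\Q-K_X$.
\end{proof}

\subsection{Characteristic zero}\label{S:zero}
Let $(X,B)\to Z$ be as in Conjecture \ref{conj} in characteristic zero, with $Z$
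affine, and fix $E$ above $D$. Write $B\sim_\Q H+G$ with $H$ ample and $G\ge0$. For
small rational $\eta>0$ put $\Delta=(1-\eta)B+\eta G$. Then $(X,\Delta)$ is klt and
$-(K_X+\Delta)$ is ample over $Z$. The associated affine cone is klt, so its
reduction modulo a large prime is strongly $F$-regular \cite{Tak}. The reduction
of $(X,\Delta)$ is therefore $F$-split over the base; compare
\cite[Theorem 5.1]{SS}.

Spreading out a log resolution containing $E$ preserves the $\epsilon$-lc
condition, the log discrepancies of $E$, and $m(E/D)$. The constant in Theorem
\ref{T:two} is independent of the prime. Applying that theorem and letting
$\eta\to0$ gives $a(E,X,B)\ge\delta\,m(E/D)$. This recovers Conjecture \ref{conj} in
characteristic zero, first proved in \cite{Bi23}, where moreover $\delta$ depends
only on $\epsilon$ and the relative dimension.

\end{document}
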